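\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\T}{\mathbb T}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}

\begin{document}
\title[Small doubling and Steiner's construction]{Sets of doubling less than three and Steiner's construction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sets whose sumset is less than three times as large as the set itself. We prove that the $3k-4$ conjecture modulo a prime holds asymptotically at every density, and that its analogue for compact connected abelian groups holds exactly.
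\end{abstract}

\maketitle

\section{Introduction}
Let $p$ be a prime and let $\Zp$ be the group of integers modulo $p$. For a nonempty set $A\subset\Zp$, we write $A+A$ for the set of sums of two elements of $A$, and we define $r$ by
\[
|A+A|=2|A|+r .
\]

A finite set of integers with $|A+A|\le 3|A|-4$ is contained in an arithmetic progression with $|A+A|-|A|+1$ terms. This is Freiman's $3k-4$ theorem \cite{Freiman}. The {\bf $3k-4$ conjecture}, in the form given by Serra and Z\'emor \cite{SZ}, predicts the same conclusion in $\Zp$ whenever $A+A\ne\Zp$ and
\[
\min\big(\,|A|,\ p-|A+A|\,\big)\ \ge\ r+4 .
\]

\medskip

The known cases require either a small doubling constant or a small density. Freiman treated $|A+A|\le 2.4|A|-3$ with $|A|<p/35$. Lev and Shkredov \cite{LSh} reached the constant $2.59$ for $100<|A|<0.0045p$, Lev and Serra \cite{LSe} reached $2.7652$ for densities below $1.25\cdot10^{-6}$, and Green and Ruzsa \cite{GR} reached $3$ for densities below $10^{-215}$. With no extra restriction on the density, the constant $2.0001$ of \cite{SZ} was raised to $2.01$ by Grynkiewicz \cite{Gry}, and $2.136$ is available when $|A+A|\le 3p/4$, see \cite{CGG}.

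\medskip

Our approach comes from the work of Pereira and Perrone on integrable $1$-forms \cite{PP}. Following Bouetou and Dufour, they use Steiner's construction of rational normal curves to pass from finitely many solutions of a system of quadratic equations, in general position, to a curve of solutions. We apply this principle to the quadrics $z_az_b=z_{a'}z_{b'}$ that record the relations $a+b=a'+b'$ in $A$, see Section \ref{S:steiner}. It gives the conclusion of the conjecture when the bounds are imposed on a slightly larger sumset.

\begin{THM}\label{T:1}
Let $A\subset \Zp$ with $0<|A|<p/2$, let $d\in \Zp$ be nonzero, and put $S=A+A+\{0,d\}$. If $|S|\le 3|A|-3$ and $|S|<p/2+|A|$, then $A$ is contained in an arithmetic progression with $|A+A|-|A|+1$ terms.
\end{THM}

After a small modification of $A$, one can choose $d$ so that the passage from $A+A$ to $S$ costs almost nothing. This leads to our main result.

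\begin{THM}\label{T:2}
For every $\varepsilon>0$ there is a constant $C$ with the following property. If $p$ is a prime and $A\subset\Zp$ satisfies $A+A\ne\Zp$ and
\[
\min\big(\,|A|,\ p-|A+A|\,\big)\ \ge\ (1+\varepsilon)\,r+C ,
\]
then $A$ is contained in an arithmetic progression with $|A+A|-|A|+1$ terms.
\end{THM}

The conjecture has a continuous counterpart, which asks for the sharp stability version of Kneser's inequality $\mu(A+A)\ge\min(1,2\mu(A))$. It is the case of equal summands of a conjecture that originates with Bilu \cite{Bilu} and was formulated for the circle $\T=\mathbb R/\Z$ by Candela and de Roton \cite{CR}. They proved this case on $\T$ for doubling at most $2.0001$. For general groups, sets of doubling close to $2$ are described in \cite{Tao, CI}. In this setting the error term of Theorem \ref{T:2} disappears.

\begin{THM}\label{T:3}
Let $G$ be a compact connected abelian group with inner Haar probability measure $\mu$. If $A\subset G$ satisfies
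\[
\mu(A+A)<\min\big(\,1,\ 3\mu(A),\ \tfrac12+\mu(A)\,\big),
\]
then there is a continuous surjective homomorphism $\chi:G\to\T$ such that $\chi(A)$ is contained in a closed arc of length $\mu(A+A)-\mu(A)$.
\end{THM}

The examples of Section \ref{S:examples} show that both the hypothesis and the conclusion of Theorem \ref{T:3} are optimal.

\medskip

We do not prove the discrete conjecture in full. The sets for which the minimum in Theorem \ref{T:2} lies between $r+4$ and $r+o(r)$ are not covered in general, and the constant $C$, which comes from a removal lemma, is very large. Still, for large sets, Freiman's constants $2.4$ and $1/35$ can now be replaced simultaneously by $3-\varepsilon$ and $1/4$.

\begin{COR}
For every $\varepsilon>0$ there is a constant $k_0$ such that every $A\subset\Zp$ with $k_0\le|A|\le p/4$ and $|A+A|\le(3-\varepsilon)|A|$ is contained in an arithmetic progression with $|A+A|-|A|+1$ terms.
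\end{COR}
\begin{proof}
We have $r\le(1-\varepsilon)|A|$, so that $p-|A+A|\ge |A|\ge(1+\varepsilon)r+\varepsilon^2|A|$. Theorem \ref{T:2} applies as soon as $\varepsilon^2k_0\ge C$.
\end{proof}

\section{Tangent lines and the proof of Theorem \ref{T:1}}\label{S:steiner}

\subsection{Steiner's construction}
The hyperplanes through $n-1$ points of a rational normal curve in $\mathbb P^n$ form a pencil, spanned by two linear forms $s$ and $v$. Steiner's construction rests on the fact that $v/s$ is a coordinate on the curve. At each of the $n-1$ base points this ratio is $0/0$, and its true value is determined by the tangent line.

We will argue in the opposite direction. Starting from a finite set of points, we show that such ratios have consistent values at the base points. We deduce that the quadrics through the set have a common tangent line. For the quadrics $z_az_b=z_{a'}z_{b'}$, a common tangent line at $(1:\dots:1)$ amounts to a nonconstant {\bf Freiman homomorphism}, that is, a nonconstant function $f$ on $A$ such that $f(a)+f(b)$ depends only on $a+b$.

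Several ingredients are classical. Steiner's pencils are used to study points on many quadrics in Castelnuovo's lemma and in its extensions by Fano and by Eisenbud and Harris, where general position is obtained from monodromy, see \cite{Harris, Petrakiev}. The translation of sumsets into products of subspaces of a field, together with a linear form of Dyson's transform, is due to Hou, Leung and Xiang \cite{HLX}. It was applied to inverse problems in \cite{BSZ, CZ}.

\medskip

Let $A$ and $S$ be as in Theorem \ref{T:1}. After a dilation we can assume that $d=1$. Put
\[
k=|A|,\qquad g=|S|-2k,\qquad c=p-|S| .
\]
Since $|S|<p$, we have $|S|\ge|A+A|+1$, and $|A+A|\ge 2k-1$ by the Cauchy--Davenport theorem. The hypotheses therefore give
\begin{equation}\label{E:g}
0\le g<\min(k,c)\qquad\text{and}\qquad |A+A|\le 3k-4 .
\end{equation}
If $U$ and $U'$ are subspaces of an algebra, then $UU'$ denotes the span of the products of their elements.

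\subsection{A configuration with large monodromy}
The $p$-th roots of unity, mapped by the monomials with exponents in $A$, lie on the quadrics above. They do not have enough symmetry for our argument, so we replace each of them by a block of $M$ points.

Let $M$ be a large multiple of $p$. Choose a polynomial $\varphi\in\mathbb C[x]$ of degree $M$ having $M-1$ critical values whose $p$-th powers are distinct and nonzero. One can take $x^M-Mx$ plus a general constant. Put $\lambda=\varphi^p$, $K_0=\mathbb C(\lambda)$ and $R_0=\mathbb C(x)$. The monomials $\varphi^ax^i$ with $0\le a<p$ and $0\le i<M$ form a basis of $R_0$ over $K_0$.

Let $\Omega$ be an algebraic closure of $K_0$, and let $\Gamma\subset\Omega$ be the set of the $pM$ solutions $P$ of $\varphi(P)^p=\lambda$. We identify $R_0\otimes_{K_0}\Omega$ with the algebra $\Omega^\Gamma$ of functions on $\Gamma$. The trace $\Tr$ of a function is the sum of its values. An automorphism $\sigma$ of $\Omega$ over $K_0$ acts on $\Omega^\Gamma$ by $(\sigma f)(\sigma P)=\sigma(f(P))$. This action respects products and fixes $R_0$.

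The {\bf blocks} of $\Gamma$ are the $p$ fibers of $\varphi$. We call a subset of $\Gamma$ {\bf balanced} if it has the same number of points in every block.

\begin{lemma}\label{L:position}
Let $D\subset \Gamma$ be balanced.
\begin{enumerate}
\item Every permutation of $\Gamma$ that preserves each block is induced by an automorphism of $\Omega$ over $K_0$. The automorphisms that preserve $D$ act transitively on $D$ and on $\Gamma\setminus D$.
\item If $U\subset\Omega^\Gamma$ is spanned by elements of $R_0$, then the restriction map $U\to\Omega^D$ is injective or surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t\in\Omega$ satisfy $t^p=\lambda$. The blocks are the generic fibers of the coverings $\varphi(x)=\zeta t$ of the affine $t$-line, where $\zeta^p=1$. Each of these coverings is connected and simply branched. Its monodromy group is thus transitive and generated by transpositions, so it is the full symmetric group. By the choice of $\varphi$, the $p$ coverings have disjoint branch loci. Hence the Galois group over $\mathbb C(t)$ is the product of the symmetric groups of the blocks. The Galois group over $K_0$ also permutes the blocks transitively, and (1) follows.

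Suppose that $D\neq\Gamma$ and that $U\to\Omega^D$ is not surjective. Then, as a linear form on $U$, the evaluation at some $Q\in D$ is a combination of the evaluations at $D\setminus\{Q\}$. Exchanging $Q$ with a point $Q'\notin D$ of the same block, we see that the evaluation at $Q'$ is a combination of the evaluations at $D$. By (1) this holds for every point of $\Gamma\setminus D$. Thus $U\to\Omega^D$ is injective.
\end{proof}

For $T\subset\Zp$, let $U(T)\subset R_0$ be the $K_0$-span of the monomials $\varphi^ax^i$ with $a\in T$ and $0\le i<M$. It does not depend on the integers chosen to represent $T$. Division by $\varphi$ shows that $U(A)U(A)\subset U(S)$. Let $\cA=U(A)$, and let $\cC$ be the orthogonal complement of $U(S)$ for the trace form. Then
\begin{equation}\label{E:trio}
\dim\cA=kM,\qquad \dim\cC=cM,\qquad \Tr(\cA\cA\cC)=0 .
\end{equation}
Let $W\subset\Omega^\Gamma$ be the $\Omega$-span of $\cA$. For $D\subset\Gamma$ we write $W(-D)$ for the space of elements of $W$ that vanish on $D$.

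\subsection{Values at the base points}
The next proposition is the heart of the paper. The space $V$ plays the role of Steiner's pencil.

\begin{prop}\label{P:key}
Let $D\subset\Gamma$ be a balanced set with $kM-\delta$ points, where $0<\delta<M/2$, and let $V=W(-D)$. Then $V\cdot W(-P)\neq V\cdot W$ for every $P\in D$.
\end{prop}
\begin{proof}
Let $K\subset\Omega$ be the field fixed by the automorphisms that preserve $D$. Until the last paragraph we work over $K$, and we keep the names $\cA$ and $\cC$ for the $K$-spans of these spaces. By Lemma \ref{L:position} (1), the $K$-span of $R_0$ is a product of two fields
\[
R=L\times L' ,
\]
where $L$ consists of the elements supported on $D$ and $L'$ of those supported on $\Gamma\setminus D$. We write $\xi=\xi_D+\xi'$ for the corresponding decomposition of $\xi\in R$, and $X_D$, $X'$ for the projections of a subspace $X$. Put $n=\dim L=kM-\delta$. The dimension of $L'$ is $(p-k)M+\delta$, which exceeds both $kM$ and $cM$. By Lemma \ref{L:position} (2),
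\[
\cA_D=L,\qquad \dim\cC_D=\min(n,cM),\qquad \dim\cA'=kM,\qquad\dim\cC'=cM .
\]
In particular $\cA\cap L'$ has dimension $\delta$, and it spans $V$ over $\Omega$. Choose a basis $v_1=s,v_2,\ldots,v_\delta$ of it. The element $s$ is invertible in $L'$.

Let us call a quadruple of subspaces $(X,X^+,Y,Y^+)$ of $R$ {\it admissible} if $X\subset X^+$, $Y\subset Y^+$ and
\begin{itemize}
\item[(a)] $\Tr(\cA XY^+)=\Tr(\cA X^+Y)=0$;
\item[(b)] $\Tr(sX^+Y^+)=0$;
\item[(c)] $\dim X_D+\dim Y_D>n+h$, where $h=\dim L'-\dim(X^+)'-\dim(Y^+)'$.
\end{itemize}
The quadruple $(\cA,\cA,\cC,\cC)$ is admissible. Indeed, (a) and (b) follow from \eqref{E:trio}. Here $h=gM+\delta$, so (c) reads $\min(kM-\delta,cM)>gM+\delta$, and this follows from \eqref{E:g}.

\smallskip

{\it Claim.} Let $(X,X^+,Y,Y^+)$ be admissible and let $v\in\cA\cap L'$. Then there are an element $u\in R$ with $su=v$ and an admissible quadruple $(\widetilde X,\widetilde X^+,\widetilde Y,\widetilde Y^+)$ such that $\widetilde X\subset X$, $\widetilde Y\subset Y$ and $\Tr(u\cA\widetilde X\widetilde Y)=0$.

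\smallskip

To prove the claim, let $u'=v/s\in L'$ and set
\[
X_1=\{\xi\in X \mid u'\xi'\in(X^+)'\},\qquad Y_1=\{\eta\in Y\mid u'\eta'\in (Y^+)'\}.
\]
Put $\rho_X=\dim X/X_1$ and $\rho_Y=\dim Y/Y_1$. The space $(X^+)'+u'X'$ has dimension $\dim (X^+)'+\rho_X$. By (a) and (b), it is orthogonal to $(Y^+)'$ for the nondegenerate form $(\xi,\eta)\mapsto\Tr(s\xi\eta)$ on $L'$. Hence $\rho_X\le h$. On the other hand, (c) gives $\dim X_D>h$. It follows that $(X_1)_D\neq0$, and in the same way $(Y_1)_D\ne0$.

For $\xi\in X_1$ choose $\xi^+\in X^+$ with $(\xi^+)'=u'\xi'$, and for $\eta\in Y_1$ choose $\eta^+\in Y^+$ with $(\eta^+)'=u'\eta'$. The element $\xi^+\eta-\xi\eta^+$ belongs to $L$, and it is orthogonal to $\cA$ by (a). Since $\cA_D=L$, it is zero. Thus
\[
\xi^+_D\,\eta_D=\xi_D\,\eta^+_D\qquad\text{for all }\xi\in X_1,\ \eta\in Y_1 .
\]
Now $L$ is a field, and neither $(X_1)_D$ nor $(Y_1)_D$ is zero. So there is a single $\tau\in L$ such that $\xi^+_D=\tau\xi_D$ and $\eta^+_D=\tau\eta_D$ for all these $\xi$ and $\eta$. This is the value of $v/s$ at the base points. The element $u=\tau+u'$ satisfies
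\[
su=v,\qquad uX_1\subset X^+,\qquad uY_1\subset Y^+ .
\]

We now perform a Dyson transform in the cheaper of the two directions. The definition of admissibility is symmetric, so we can assume that $\rho_X\le\rho_Y$. Take
\[
(\widetilde X,\widetilde X^+,\widetilde Y,\widetilde Y^+)=(X_1,\ X^+,\ Y,\ Y^++uY).
\]
The spaces $u\cA X_1Y$ and $suX^+Y=vX^+Y$ are both contained in $\cA X^+Y$, so their traces vanish. This gives (a) and (b) for the new quadruple, as well as the last assertion of the claim. In (c), the left side decreases by at most $\rho_X$, while $h$ decreases by $\rho_Y$. The claim is proved.

\smallskip

Put $u_1=1$ and apply the claim successively to $v_2,\ldots,v_\delta$. We obtain elements $u_i$ with $su_i=v_i$, and subspaces $X$ and $Y$, such that
\[
\Tr(NXY)=0\quad\text{for}\quad N=u_1\cA+\dots+u_\delta\cA,\qquad\text{and}\qquad \dim X_D+\dim Y_D>n .
\]
If $\Delta$ were a nonzero element of $N\cap L$, then $\Delta X_D$ and $Y_D$ would be orthogonal subspaces of $L$ whose dimensions add up to more than $n$. Hence $N\cap L=0$. After extending scalars, no nonzero element of $u_1W+\dots+u_\delta W$ is supported on $D$.

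Choose $e\in W$ with $e(P)=1$, and suppose that $se=\sum v_i\alpha_i$ with $\alpha_i\in W(-P)$. As $s$ has no zeros outside $D$, the function $u_1e-\sum u_i\alpha_i$ is supported on $D$. But its value at $P$ is $1$. This contradiction shows that $se\notin V\cdot W(-P)$.
\end{proof}

\subsection{Existence of a tangent line}
Proposition \ref{P:key} concerns only the quadrics that contain the span of $D$. The monodromy allows us to pass to all the quadrics through $\Gamma$.

\begin{lemma}\label{L:tangent}
If $M$ is large enough, then $W(-P)\cdot W(-P)\ne W(-P)\cdot W$ for some $P\in\Gamma$.
\end{lemma}
\begin{proof}
Let $D_0$ be a balanced set with $kM$ points. By Lemma \ref{L:position}, $W$ has a basis $(e_Q)_{Q\in D_0}$ dual to the evaluations at $D_0$. Fix $P\in D_0$ and put $E=D_0\setminus\{P\}$. For $J\subset E$ and $Q\in E$ set
\[
U_J=\langle\, e_{Q'}e_{Q''}\mid Q'\in J,\ Q''\in E\,\rangle,\qquad \Sigma_Q=\langle\, e_Qe_{Q'}\mid Q'\in E,\ Q'\neq Q\,\rangle .
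\]
We look for a small set $J$ such that $\Sigma_Q\subset U_J$ for every $Q\in E$.

Let $m=\lceil\sqrt M\,\rceil$. Fix a block, and choose distinct points $Q_1,\ldots,Q_m\in E$ in it. Since $\dim\Omega^\Gamma\le pm^2$, there is an index $i$ such that $\dim U_{T\cup\{Q_i\}}/U_T\le pm$, where $T=\{Q_1,\ldots,Q_{i-1}\}$. Modulo $U_T$, the space $\Sigma_{Q_i}$ is therefore spanned by the products $e_{Q_i}e_{Q'}$ with $Q'$ in a set $T'\subset E\setminus\{Q_i\}$ of at most $pm$ points. Hence
\[
\Sigma_{Q_i}\subset U_{T\cup T'}\qquad\text{and}\qquad Q_i\notin T\cup T' .
\]
Let $Q\in E$ be any other point of the block. If $Q\notin T\cup T'$, we apply an automorphism that induces the transposition of $Q$ and $Q_i$, and we get $\Sigma_Q\subset U_{T\cup T'}$. If $Q\in T\cup T'$, this inclusion holds by definition.

The union of the sets $T\cup T'$ over all blocks has at most $p(p+1)m$ points. For large $M$ it is contained in a balanced set $J\subset E$ with $\delta=p^2(p+1)m<M/2$ points. Put $D=D_0\setminus J$ and $V=W(-D)$. Then $U_J=V\cdot W(-P)$, and
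\[
W(-P)\cdot W(-P)=V\cdot W(-P)+\langle\, e_Q^2\mid Q\in E\setminus J\,\rangle .
\]
The first summand vanishes on $D$, and the squares in the second are independent on $D$. So every element of $W(-P)\cdot W(-P)$ that vanishes on $D$ belongs to $V\cdot W(-P)$. By Proposition \ref{P:key}, the subspace $V\cdot W$ of $W(-P)\cdot W$ is not contained in $W(-P)\cdot W(-P)$.
\end{proof}

\begin{lemma}\label{L:hom}
There is a nonconstant Freiman homomorphism $A\to\Z$.
\end{lemma}
\begin{proof}
Take $P$ as in Lemma \ref{L:tangent}, and $e\in W$ with $e(P)=1$. There is a linear form $\theta$ on $W\cdot W$ that vanishes on $e^2$ and on $W(-P)\cdot W(-P)$, but not on $eW(-P)$. The linear form $\partial\alpha=\theta(e\alpha)$ does not vanish on $W(-P)$, and
\[
\theta(\alpha\beta)=\alpha(P)\,\partial\beta+\beta(P)\,\partial\alpha\qquad\text{for all }\alpha,\beta\in W .
\]
The element $P$ is transcendental over $\mathbb C$, so $P$, $\varphi(P)$ and $\varphi'(P)$ are nonzero. For $a\in A$ and $0\le i<M$ put
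\[
F(a,i)=\frac{\partial(\varphi^ax^i)}{\varphi(P)^aP^i},\qquad\text{so that}\qquad F(a,i)+F(b,j)=\frac{\theta(\varphi^{a+b}x^{i+j})}{\varphi(P)^{a+b}P^{i+j}} .
\]
As $\varphi^p$ is a scalar, these quotients depend on the exponent of $\varphi$ only modulo $p$. Thus $F(a,i)+F(b,j)$ depends only on $a+b\in\Zp$ and on $i+j$. It follows that $f=F(\cdot,0)$ is a Freiman homomorphism, and that $F(a,i)=f(a)+i\kappa$ for some $\kappa\in\Omega$.

Suppose that $f$ is a constant $f_0$. For $y\in A+A$ and any polynomial $q$ of degree at most $2M-2$, we then have
\[
\theta(\varphi^yq)=\varphi(P)^y\big(2f_0\,q(P)+\kappa\, P\,q'(P)\big).
\]
There is a $y$ such that both $y$ and $y+1$ belong to $A+A$, since otherwise $|S|=2|A+A|\ge4k-2$. Computing $\theta(\varphi^y\cdot\varphi)=\theta(\varphi^{y+1}\cdot1)$ in two ways gives $\kappa=0$. Then $\partial\alpha=f_0\,\alpha(P)$ vanishes on $W(-P)$, a contradiction.

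So $f:A\to\Omega$ is not constant. Composing it with a suitable $\mathbb Q$-linear form on $\Omega$ gives the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{T:1}}
Besides Freiman's theorem, we will use Freiman's lemma \cite{Freiman}: if a finite set $Z\subset\Z^2$ is not contained in a line, then $|Z+Z|\ge3|Z|-3$. In view of \eqref{E:g} and Lemma \ref{L:hom}, Theorem \ref{T:1} is a consequence of the next statement.

\begin{lemma}\label{L:rect}
Let $A\subset\Zp$ be any set with $A+A\neq\Zp$ and $|A+A|\le3|A|-4$. If there is a nonconstant Freiman homomorphism $f:A\to\Z$, then $A$ is contained in an arithmetic progression with $|A+A|-|A|+1$ terms.
\end{lemma}
\begin{proof}
The hypotheses force $|A|\ge3$, so $p$ is odd. Let $A_i=f^{-1}(i)$ and $Z=\{(i,j)\mid 0\le j<|A_i|\}$. The sets $\bigcup_{i+i'=n}(A_i+A_{i'})$, for $n\in\Z$, are pairwise disjoint. By the Cauchy--Davenport theorem, each of them is at least as large as the fiber of $Z+Z$ over $n$. Hence $|Z+Z|\le3|Z|-4$, and $Z$ lies on a line. Since $f$ is not constant, this line is horizontal and $f$ is injective.

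We apply Freiman's theorem to $f(A)$. After an affine change of $f$, we can assume that its values lie between $0$ and $|A+A|-|A|<p$. Let $H=\{(f(a),a)\mid a\in A\}\subset\Z\times\Zp$, so that $|H+H|=|A+A|$. It suffices to show that the image of $H$ in the plane $\Zp^2$ is collinear, for then $a$ is an affine function of $f(a)$.

We show by induction on $j$ that a noncollinear subset $H_1\subset H$ with $j$ points has $|H_1+H_1|\ge 3j-3$. Order the points by their first coordinate. Let $z$ be the largest point of $H_1$, and let $H_2=H_1\setminus\{z\}$. If $H_2$ is collinear, then $H_2+H_2$ has at least $2j-3$ elements and is disjoint from $z+H_1$, which has $j$. If $H_2$ is not collinear, let $z'$ be its largest point and let $z''$ be its largest point off the line $zz'$. The sums $2z$ and $z+z'$ are too large to be in $H_2+H_2$. If $z+z''=y+y'$ with $y,y'\in H_2$, then $y$ and $y'$ are larger than $z''$, so they lie on the line $zz'$, and then so does $z''$. This is impossible. Thus there are three new sums, and the induction is complete.
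\end{proof}

\section{Almost periods and the proof of Theorem \ref{T:2}}

\subsection{Choice of the difference}
We will use Green's removal lemma \cite[Theorem 1.5]{Green}. It says that for every $\eta>0$ there is $\gamma>0$ with the following property. If three subsets of $\Zp$ give at most $\gamma p^2$ solutions of $y_1+y_2+y_3=0$, with one variable in each set, then all the solutions can be destroyed by removing at most $\eta p/2$ elements from each set. We write $\mathrm e(y)=\exp(2\pi i y)$.

\begin{lemma}\label{L:smooth}
Let $\eta>0$, let $p$ be large in terms of $\eta$, and let $A\subset\Zp$. Then there are a nonzero $d\in\Zp$ and sets $A_1\supset A$ and $B\subset A_1$ such that each of
\[
A_1\setminus B,\qquad (A_1+\{0,d\})\setminus A_1,\qquad (B+B+\{0,d\})\setminus(A+A)
\]
has at most $\eta p$ elements.
\end{lemma}
\begin{proof}
Put $J=\lceil1/\eta\rceil$ and $\beta=\gamma/(8J^3)$. Let $Z=\{z\mid -z\notin A+A\}$, and let $\nu(y)$ be the number of solutions of $a+a'+z=y$ in $A\times A\times Z$. Then $\nu(0)=0$ and
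\[
\nu(y)=\frac1p\sum_{\xi\in\Zp}\widehat A(\xi)^2\,\widehat Z(\xi)\,\mathrm e(\xi y/p),\qquad\text{where }\ \widehat A(\xi)=\sum_{a\in A}\mathrm e(-\xi a/p).
\]
By Parseval's identity, at most $\beta^{-2}$ frequencies satisfy $|\widehat A(\xi)|>\beta p$. For large $p$, the box principle gives $d\ne0$ with $|\mathrm e(\xi d/p)-1|\le\beta$ for all of them. Then $|\widehat A(\xi)|\,|\mathrm e(\xi d/p)-1|\le2\beta p$ for every $\xi$. Since $\sum|\widehat A(\xi)\widehat Z(\xi)|\le p^2$, we get $|\nu(y+d)-\nu(y)|\le2\beta p^2$. Hence $\nu(-id)\le 4J\beta p^2$ for $0\le i\le 2J$.

The sets $A+\{0,d,\ldots,jd\}$ increase with $j$. For some $j<J$ the next one has at most $\eta p$ more elements, and we let $A_1$ be the set with this index. The equation $y_1+y_2+y_3=0$ has at most $2J^2\cdot4J\beta p^2=\gamma p^2$ solutions in $A_1\times A_1\times(Z+\{0,d\})$. Apply the removal lemma, and let $B$ consist of the elements that survive in both copies of $A_1$.

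If $b,b'\in B$ and one of $b+b'$, $b+b'+d$ is outside $A+A$, then $-(b+b')$ belongs to $Z+\{0,d\}$ and must have been removed. This leaves at most $\eta p/2$ values for $b+b'$, which proves the third bound.
\end{proof}

\subsection{Sets of positive density}
It remains to recover the elements that were removed. We need the theorem of Lev and Smeliansky \cite{LSm} in the following form. If $F'\subset F$ are finite nonempty sets of integers and $F-F$ generates $\Z$, then
\begin{equation}\label{E:LS}
|F+F'|\ \ge\ \min\big(\max F-\min F+|F'|,\ \ |F|+2|F'|-3\big).
\end{equation}

\begin{prop}\label{P:dense}
Let $\varepsilon>0$ and let $p$ be large in terms of $\varepsilon$. If $A+A\neq\Zp$ and
\[
|A+A|\le\min\big(3|A|,\ p/2+|A|\big)-\varepsilon p,
\]
then $A$ is contained in an arithmetic progression with $|A+A|-|A|+1$ terms.
\end{prop}
\begin{proof}
Let $k=|A|$ and $\eta=\varepsilon/10$, and assume that $\eta p\ge10$. Take $d$, $A_1$ and $B$ from Lemma \ref{L:smooth}. We have $|B|\ge|A\cap B|\ge k-\eta p$, and
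\[
\ell:=|A+A|-k+3\eta p\ \le\ \min(2k,\,p/2)-7\eta p .
\]
In particular $\ell\le2|A\cap B|-4$. The Cauchy--Davenport theorem gives $k\le p/2$, so that $|B+B|\le|A+A|+\eta p\le p-9\eta p$. A second application gives $|B|+1<p/2$.

Fix $a\in A$ and put $B_a=B\cup\{a\}$. The set $B_a+B_a+\{0,d\}$ is contained in the union of $B+B+\{0,d\}$ and $a+A_1+\{0,d\}$. The latter set has at most $|B|+2\eta p$ elements, and at least $k$ of them are in $A+A$. Therefore
\[
|B_a+B_a+\{0,d\}|\le \ell+|B| .
\]
By Theorem \ref{T:1}, $B_a$ is contained in a progression $\Pi_a$ with at most $\ell$ terms.

All these progressions have the same difference up to sign. Indeed, as $\ell<p/2$, the position of an element in $\Pi_a$ defines an injective Freiman homomorphism $f_a:B\to\Z$. Since $|B+B|\le3|B|-4$, Freiman's lemma shows that the image of $(f_a,f_{a'})$ in $\Z^2$ lies on a line. Since $\ell\le 2|B|-2$, each of $f_a$ and $f_{a'}$ takes two consecutive values. So the line has slope $\pm1$, as required.

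After an affine transformation of $\Zp$, we can assume that every $\Pi_a$ has difference $1$, and that $B$ is represented by a set of integers with minimum $0$ and maximum $m\le\ell-1$. Lift $\Pi_a$ to an interval of integers containing $0$. Since $\ell<p/2$, this interval also contains $m$. Hence $A$ is represented by a set of integers $F\subset(m-\ell,\ell)$.

Let $F'=F\cap[0,m]$. It has at least $|A\cap B|$ elements, and so it contains two consecutive integers. The set $F+F'$ lies in $(m-\ell,m+\ell)$, so it injects into $\Zp$ and $|F+F'|\le|A+A|$. On the other hand $|F|+2|F'|-3\ge3k-2\eta p-3>|A+A|$. By \eqref{E:LS},
\[
\max F-\min F\le|A+A|-|F'|\le\ell<p/2 .
\]
The lift $A\to F$ is therefore a Freiman homomorphism, and Lemma \ref{L:rect} applies.
\end{proof}

\subsection{Proof of Theorem \ref{T:2}}
We can assume that $\varepsilon<1$ and $C\ge10$. As $r\ge-1$, both $|A|$ and $p-|A+A|$ are then at least $r+4$. We also have $p\ge C-2$, so $p$ is as large as we please.

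Two ranges are already known. By \cite{GR}, there is an absolute constant $\gamma_0>0$ such that every set with $|A|\le\gamma_0p$ and $|A+A|\le3|A|$ is Freiman isomorphic to a set of integers. In this case Lemma \ref{L:rect} applies. By \cite[Theorem 3]{SZ}, the $3k-4$ conjecture holds when $p>2^{94}$ and $r+1\le10^{-4}|A|$.

In the remaining case $r+1>10^{-4}\gamma_0p$. The hypothesis gives
\[
3|A|-|A+A|=|A|-r\ge\varepsilon(r+1)
\]
and
\[
p/2+|A|-|A+A|=\tfrac12\big(p-|A+A|-r\big)\ge\tfrac12\varepsilon(r+1).
\]
We conclude by Proposition \ref{P:dense}, with $10^{-4}\gamma_0\varepsilon/2$ in place of $\varepsilon$. \qed

\section{Compact groups and the proof of Theorem \ref{T:3}}

The passage from $\Zp$ to compact groups follows the method of Bilu \cite{Bilu} and of Candela and de Roton \cite{CR}. By a character we mean a continuous homomorphism to $\T$. A nonzero character of a connected group is surjective. If a character $\chi$ of a compact abelian group maps a compact set $F$ into an arc of length $\ell<1/2$, then
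\begin{equation}\label{E:fourier}
\Big|\int_F\mathrm e(\chi)\,d\mu\Big|\ge\mu(F)\cos(\pi\ell).
\end{equation}

\subsection{Unions of boxes}
\begin{lemma}\label{L:boxes}
Theorem \ref{T:3} holds when $G=\T^n$ and $A$ is a finite union of closed boxes with nonempty interior.
\end{lemma}
\begin{proof}
Put $\ell=\mu(A+A)-\mu(A)<1/2$. For a prime $p$, let $H_p\subset\T^n$ be the subgroup of order $p$ generated by $(1,m,\ldots,m^{n-1})/p$, where $m=\lfloor p^{1/n}\rfloor$. A fixed nonzero character of $\T^n$ is nonzero on $H_p$ for large $p$, so these subgroups equidistribute. The sets $A_p=A\cap H_p$ thus satisfy
\[
|A_p|=(\mu(A)+o(1))\,p,\qquad |A_p+A_p|\le(\mu(A+A)+o(1))\,p .
\]
By Proposition \ref{P:dense}, a nonzero character $\chi_p$ of $H_p$ maps $A_p$ into an arc $I_p$ of length $\ell+o(1)$.

By \eqref{E:fourier}, the average of $1_A\,\mathrm e(\chi_p)$ over $H_p$ has modulus at least some fixed $\kappa>0$ for large $p$. Choose a trigonometric polynomial $q$ with $\int|1_A-q|\,d\mu<\kappa/2$. As $|1_A-q|$ is Riemann integrable, the average of $q\,\mathrm e(\chi_p)$ over $H_p$ is nonzero for large $p$. Hence $-\chi_p$ is the restriction of one of the finitely many frequencies of $q$.

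Along a subsequence, all the $\chi_p$ are restrictions of a single nonzero character $\chi$, and the arcs $I_p$ converge to a closed arc $I$ of length $\ell$. Every point of $A$ is a limit of points of the sets $A_p$, so $\chi(A)\subset I$.
\end{proof}

\subsection{Proof of Theorem \ref{T:3}}
Put again $\ell=\mu(A+A)-\mu(A)$. Choose $\eta_0>0$ such that the hypothesis still holds when $\mu(A)$ is decreased by $\eta_0$ and $\mu(A+A)$ is increased by $\eta_0$. In particular $\ell+2\eta_0<1/2$.

Let $0<\eta\le\eta_0$, and let $F\subset A$ be a compact set with $\mu(F)>\mu(A)-\eta$. We claim that some nonzero character maps $F$ into a closed arc of length $\ell+2\eta$. Choose an open neighborhood $U$ of $0$ with $\mu(F+F+U+U)<\mu(A+A)+\eta$. Since $G$ is an inverse limit of tori, there are a continuous surjective homomorphism $\psi:G\to\T^n$ and a neighborhood $U'$ of $0$ in $\T^n$ with $\psi^{-1}(U')\subset U$. Cover $\psi(F)$ by finitely many closed boxes whose union $B$ is contained in $\psi(F)+U'$. Then $F\subset\psi^{-1}(B)\subset F+U$, so that
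\[
\mu(B)>\mu(A)-\eta\qquad\text{and}\qquad\mu(B+B)<\mu(A+A)+\eta .
\]
Lemma \ref{L:boxes} applied to $B$ proves the claim.

Now fix a compact set $F_0\subset A$ of positive measure. By \eqref{E:fourier} and Bessel's inequality, the nonzero characters that map $F_0$ into an arc of length $\ell+2\eta_0$ form a finite set $\mathcal X$. Suppose that none of them maps $A$ into a closed arc of length $\ell$. By compactness of the space of arcs, there are a finite set $E\subset A$ and $0<\eta\le\eta_0$ such that no element of $\mathcal X$ maps $E$ into a closed arc of length $\ell+2\eta$. This contradicts the claim, applied to a compact set $F$ containing $F_0\cup E$. \qed

\section{Examples}\label{S:examples}

The examples below are subsets of $\T$. Up to sign, the nonzero characters of $\T$ are the maps $y\mapsto ny$ with $n\ge1$.

\subsection{An arc and a point}
Let $0<a<1/4$ and $A=[0,a]\cup\{y\}$, where $a<y<1/2$. The shortest arc containing $A$ has length $y$.

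If $y\le2a$, then $\mu(A+A)-\mu(A)=y$, and no character maps $A$ into a shorter arc. So the length in Theorem \ref{T:3} cannot be reduced.

If $y>2a$, then $\mu(A+A)=3\mu(A)<\frac12+\mu(A)$, and no character maps $A$ into an arc of length $2a$. This is clear for $n=1$ and for $n\ge3$. For $n=2$ the arc would have to be $[0,2a]$, which does not contain $2y$. So the inequality $\mu(A+A)<3\mu(A)$ has to be strict.

\subsection{Two arcs}
The next set is modelled on an example of Serra and Z\'emor \cite{SZ}, see also \cite{CR}. Let $0<b<1/8$ and
\[
A=[-b,0]\cup\big[\tfrac14-b,\tfrac12\big],\qquad\text{so that}\qquad A+A=\big[\tfrac14-2b,1\big].
\]
Then $\mu(A+A)=\frac12+\mu(A)<\min(1,3\mu(A))$. Both gaps of $A$ are shorter than $1/2$, and for $n\ge2$ the image of the second arc is longer than $1/2$. Thus no character maps $A$ into a half circle, and the inequality $\mu(A+A)<\frac12+\mu(A)$ has to be strict as well.

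\begin{center}{\S}\end{center}

\bigskip

Two questions remain open. The first is the removal of $\varepsilon$ from Theorem \ref{T:2}. The summand $\{0,d\}$ in Theorem \ref{T:1} is the price of the monodromy that makes $L$ a field in Proposition \ref{P:key}, and we do not know how to run the argument on the roots of unity themselves. The second is the case of distinct summands in the conjecture of \cite{CR}, for which one would need a common tangent line to the quadrics that record the relations in $A+B$.

\end{document}
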